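\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ques}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ctm}{\mathfrak{c}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\hyp}{\textup{($\dagger$)}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title{Dowker Spaces with a $\sigma$-Disjoint Base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose there is no weakly Mahlo cardinal below $\beth_\omega$, as happens under GCH or whenever $\aleph_\omega$ is a strong limit. We construct a collectionwise normal space which is the union of countably many open metrizable subspaces and is not countably paracompact. Hence, if every normal space with a $\sigma$-disjoint base is paracompact, then there is a weakly Mahlo cardinal below $\beth_\omega$. When also $\mathfrak{b}=\omega_1$, the space can be made $\K(\omega^\omega)$-metrizable, which answers a question of Feng, Gartside and Morgan under GCH. The space remains Dowker after any number of random reals are added.
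\end{abstract}

\maketitle

\section{Introduction}

A \emph{Dowker space} is a normal $T_1$ space which is not countably paracompact. A family of sets is \emph{$\sigma$-disjoint} if it is a countable union of pairwise disjoint families, and a space is \emph{screenable} if its open covers have $\sigma$-disjoint open refinements. For a directed set $P$, Feng, Gartside and Morgan \cite{FGM} call a space \emph{$P$-metrizable} if it has a base which is the union of locally finite families $\B_{p,n}$, increasing with $(p,n)\in P\times\N$. The main case is $P=\K(M)$, the compact subsets of a separable metrizable space $M$ under inclusion. A countable union of open metrizable subspaces has a $\sigma$-disjoint base, and a space with a $\sigma$-disjoint base is screenable and first countable.

Nagami \cite{Na} proved that normal, screenable, countably paracompact spaces are paracompact. Countable paracompactness cannot be omitted: screenable Dowker spaces were constructed by Rudin \cite{Ru83} from $\diamondsuit^{++}$, and by Balogh \cite{Ba} in ZFC. These examples leave open Rudin's problem of whether every normal space with a $\sigma$-disjoint base is paracompact (see \cite{Pe,Ru90}). They also leave open Reed's problem \cite{Re} of whether a normal union of countably many open metrizable subspaces is metrizable; such unions were studied by Corson and Michael \cite{CM}. We know of no published counterexample to either, under any hypothesis. The same gap appears in \cite{FGM}, where normal, countably paracompact, $\K(M)$-metrizable spaces are shown to be paracompact, and Question~4 asks for a $\K(M)$-metrizable Dowker space.

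Even a first countable Dowker space is not known in ZFC. There are examples under CH \cite{JKR}, under Martin's Axiom \cite{Be}, and when no inner model has a measurable cardinal \cite{Go}. See \cite{CR} for a recent account of small Dowker spaces.

Here we answer the problems of Rudin and Reed in the negative, assuming only:
\begin{center}
\hyp\quad there is no weakly Mahlo cardinal below $\beth_\omega$.
\end{center}
Under \hyp\ there is a collectionwise normal Dowker space which is an increasing union of countably many open metrizable subspaces (Theorem~\ref{main}). The hypothesis follows from GCH, from `$\aleph_\omega$ is a strong limit', and from `there is no Mahlo cardinal in $L$'. So a positive answer to either problem needs large cardinals, and needs a weakly Mahlo cardinal to lie below $\beth_\omega$ (Theorem~\ref{consequences}). If in addition $\mathfrak{b}=\omega_1$, the space can be made $\K(\omega^\omega)$-metrizable (Theorem~\ref{km}). We have not been able to eliminate \hyp. However, the example survives the addition of random reals (Theorem~\ref{random}). Thus the Product Measure Extension Axiom, which settles the Normal Moore Space Conjecture, does not give a positive answer to these problems.

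The space carries a proper $\sigma$-ideal generated by clopen metrizable sets $W_q$, and one of any two disjoint closed sets lies in the ideal. There are $2^{\beth_\omega}$ sets $W_q$, and the countably many basic neighborhoods of a point must between them decide all of these. The difficulty is to make enough neighborhoods meet in spite of this. It is overcome by Proposition~\ref{codes}, the only step of the construction which uses \hyp. Attaching separations to neighborhoods, and letting neighborhoods meet only when their decisions agree, is an idea from the normal spaces of Navy and Fleissner (see \cite{Fl82}). Countable elementary submodels were brought to Dowker spaces by Balogh. Proposition~\ref{codes} is in the spirit of Ulam matrices and of Hajnal's extension of them to inaccessible cardinals \cite{Ha}.

\section{Preliminaries}

\subsection{Models and Fans}

For set theory we follow \cite{Je}. Throughout, $\nu=\beth_\omega$ and $H=H(\nu^+)$. Every subset of $H$ of size at most $\nu$ is an element of $H$, and $|H|=2^\nu=\prod_n\beth_n$. Fix an injection $\pi:H\to\prod_n\beth_n$. Write $q|n$ for $\pi(q)\res n$, which is an element of $\Gamma_n=\prod_{i<n}\beth_i$. Fix also a well-order $\prec$ of $H$, and injections $e_\delta:\delta\to\omega$ for $\delta<\omega_1$. For a limit ordinal $\zeta<\nu$, let $h_\zeta:\cf\zeta\to\zeta$ be the $\prec$-least strictly increasing, continuous, cofinal map.

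A \emph{model} is a countable elementary substructure $N$ of $(H,\in,\prec,\pi)$. Put $\delta_N=N\cap\omega_1$ and $\chi_N(\kappa)=\sup(N\cap\kappa)$. For sets of models, `club' and `stationary' refer to $[H]^\omega$. By \emph{pressing down} we mean that a function which chooses an element from each model in a stationary set is constant on a stationary subset.

Call $T\subseteq H$ \emph{thin} if $\{q|n:q\in T\}$ is countable for every $n$. Thin sets have size at most $\ctm$. For each model $N$, the set
\[T(N)=\{q\in H: q|n\in N\text{ for all }n\}\]
is thin and contains $N$.

A sequence of sets is \emph{point-finite} if nothing belongs to the $\alpha$th set for infinitely many $\alpha$. A \emph{fan} is a triple $F=(l,(E_\alpha)_{\alpha<\omega_1},(T_\alpha)_{\alpha<\omega_1})$, where $l<\omega$, $(E_\alpha)$ is a point-finite sequence of subsets of $\Gamma_l$, and $(T_\alpha)$ is a point-finite sequence of thin sets. Each fan is an element of $H$, and describes the point-finite sequence
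\[F_\alpha=\{q\in H:q|l\in E_\alpha\}\cup T_\alpha\qquad(\alpha<\omega_1).\]
The sequences described by fans are closed under termwise unions of two sequences, and under passing to subsequences. (Subsequences always have length $\omega_1$.) If $F$ and $q$ belong to a model $N$, then so does the finite set $\{\alpha:q\in F_\alpha\}$. Hence
\begin{equation}\label{miss}
F_\alpha\cap N=\emptyset\quad\text{whenever }F\in N\text{ and }\alpha\ge\delta_N.
\end{equation}

A sequence $(Y_i)_{i<\omega_1}$ of subsets of $H$ is \emph{$F$-sparse} if each $Y_i$ meets $F_\alpha$ for only finitely many $\alpha<i$. Subsequences of $F$-sparse sequences are $F$-sparse.

\begin{lemma}\label{sparse}
If $(Y_i)$ is $F$-sparse, then it has a subsequence $(Y_{i(\alpha)})$ such that $Y_{i(\alpha)}\cap F_\alpha=\emptyset$ for all but finitely many $\alpha$.
\end{lemma}

\begin{proof}
Call $\alpha$ bad if $F_\alpha$ meets $Y_i$ for all but countably many $i$. Given a countably infinite set of bad ordinals, any sufficiently large $i$ would violate sparseness. So only finitely many $\alpha$ are bad, and $i(\alpha)$ can be chosen by recursion.
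\end{proof}

\subsection{Point-Finite Families from Stationary Sets}

We first choose $\omega_1$ models from a stationary set so that each falls into gaps of prescribed cofinality in the later ones.

\begin{lemma}\label{gaps}
Let $\kappa_1<\dots<\kappa_n<\nu$ be regular cardinals, where $n\ge2$, $\kappa_1=\omega_1$ and $\kappa_2=\omega_2$. Let $S$ be a stationary set of models, all containing these cardinals. Then there are $N_\alpha\in S$, for $\alpha<\omega_1$, such that whenever $\alpha<\beta$:

(i) $\delta_{N_\alpha}<\delta_{N_\beta}$;

(ii) for $2\le l\le n$, the least ordinal $\zeta\in N_\beta$ with $\zeta\ge\chi_{N_\alpha}(\kappa_l)$ is less than $\kappa_l$ and has cofinality $\kappa_{l-1}$; and

(iii) $T(N_\alpha)$ is a subset of an element of $N_\beta$.
\end{lemma}

\begin{proof}
For $2\le l\le n+1$, call a family of models \emph{$l$-cofinal} if, given $b_i<\kappa_i$ for $l\le i\le n$, it has a member $N$ with $\chi_N(\kappa_i)>b_i$ for all these $i$. Thus $(n+1)$-cofinal means non-empty. If an $l$-cofinal family is split into at most $\kappa_{l-1}$ parts, then some part is $l$-cofinal.

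\textbf{Step 1.} Let $S'\subseteq S$ be stationary, and so $2$-cofinal. We find $\delta<\omega_1$, $\xi<\omega_2$, an unbounded $I\subseteq\omega_2$, functions $v_2,\dots,v_n$, and a model $N(b)\in S'$ for each $b=(b_2,\dots,b_n)$ in $I\times\kappa_3\times\dots\times\kappa_n$, such that
\begin{gather*}
\delta_{N(b)}=\delta,\qquad N(b)\cap[\xi,b_2)=\emptyset,\\
\chi_{N(b)}(\kappa_l)=v_l(b_2,\dots,b_l)>b_l\quad(2\le l\le n).
\end{gather*}

Choose $\delta$ so that the $N\in S'$ with $\delta_N=\delta$ form a $2$-cofinal family. For each $b_2<\omega_2$ of cofinality $\omega_1$, those among them with $\chi_N(\omega_2)>b_2$ form a $3$-cofinal family. Pass to a $3$-cofinal subfamily $S'(b_2)$ on which both $\chi_N(\omega_2)$ and $\sup(N\cap b_2)$ are constant. The first constant is $v_2(b_2)$. The second is less than $b_2$, so by Fodor's lemma it is less than a fixed $\xi$ for all $b_2$ in an unbounded set $I$. For $l\ge3$, given the $l$-cofinal family $S'(b_2,\dots,b_{l-1})$ and $b_l<\kappa_l$, choose in the same way an $(l+1)$-cofinal subfamily $S'(b_2,\dots,b_l)$ on which $\chi_N(\kappa_l)$ has a constant value $v_l(b_2,\dots,b_l)>b_l$. Finally pick $N(b)\in S'(b)$.

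For $3\le l\le n$ there are only $\kappa_{l-1}$ choices of $(b_2,\dots,b_{l-1})$. So there is $\zeta_l<\kappa_l$, of cofinality $\kappa_{l-1}$, such that $b_l<\zeta_l$ always implies $v_l(b_2,\dots,b_l)<\zeta_l$. Let $Z=\bigcup_bT(N(b))$. Then $|Z|<\nu$, so $Z\in H$.

\textbf{Step 2.} By recursion on $\beta<\omega_1$, apply Step~1 to the set of those $N\in S$ which have $\delta^\alpha$, $Z^\alpha$ and $\zeta^\alpha_3,\dots,\zeta^\alpha_n$ as elements for every $\alpha<\beta$. Here a superscript $\alpha$ marks the objects obtained at stage $\alpha$. We shall put $N_\alpha=N^\alpha(b^\alpha)$. Then (i) and (iii) hold however the $b^\alpha$ are chosen. To obtain (ii) we choose $b^\alpha_2$ for all $\alpha$, then $b^\alpha_3$ for all $\alpha$, and so on. Abbreviate $v_l^\alpha(b_2^\alpha,\dots,b_l^\alpha)$ to $\chi^\alpha_l$.

Recursively choose $b_2^\beta\in I^\beta$ above every $\xi^\alpha$ for $\alpha<\omega_1$, and above every $\chi_2^\alpha$ for $\alpha<\beta$. If $\alpha<\beta$, then $\xi^\beta<\chi_2^\alpha<b_2^\beta<\chi_2^\beta$. So $\chi_2^\alpha\notin N_\beta$, and the least $\zeta\in N_\beta$ above it is less than $\omega_2$. As $N_\beta\cap\zeta\subseteq\chi_2^\alpha<\zeta$, the ordinal $\zeta$ is neither a successor nor of cofinality $\omega$. This is (ii) for $l=2$.

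For $l\ge3$, let $\eta=\sup_\alpha\chi^\alpha_{l-1}$. Since $\kappa_{l-1}\ge\omega_2$, we have $\eta<\kappa_{l-1}$. Put $b_l^\alpha=h_{\zeta_l^\alpha}(\eta)$, so that $b_l^\alpha<\chi_l^\alpha<\zeta_l^\alpha$. If $\alpha<\beta$, then $\zeta_l^\alpha\in N_\beta$ and $N_\beta\cap\kappa_{l-1}\subseteq\eta$. By elementarity $N_\beta\cap\zeta_l^\alpha\subseteq b_l^\alpha$. So the ordinal in (ii) is $\zeta_l^\alpha$.
\end{proof}

\begin{prop}\label{codes}
Assume \hyp. One can assign a function $k_N:H\to\omega$ to each model $N$ so that the following holds. For every stationary set $S$ of models and every $t<\omega$, there are $N_\alpha\in S$ $(\alpha<\omega_1)$ with $\delta_{N_\alpha}$ strictly increasing, a finite set $R$, and a fan $F$, such that for all $\alpha$,
\[\{q\in N_\alpha:k_{N_\alpha}(q)\le t\}\subseteq R\quad\text{and}\quad\{q\in H\setminus N_\alpha:k_{N_\alpha}(q)\le t\}\subseteq F_\alpha.\]
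\end{prop}

\begin{proof}
Let $\tau_0,\tau_1,\dots$ list the functions $H^2\to H$ definable without parameters in $(H,\in,\prec,\pi)$. For a model $N$ and $q\in H$, the set $N[q]=\{\tau_i(a,q):i<\omega,\ a\in N\}$ is a model containing $N\cup\{q\}$. Each $q\notin N$ has one of three types over $N$:

\emph{Type 1:} $N[q]\cap\omega_1\not\subseteq N$.

\emph{Type 2:} $N[q]\cap\omega_1\subseteq N$, but $N[q]\cap\nu\not\subseteq N$.

\emph{Type 3:} $N[q]\cap\nu\subseteq N$.

Suppose $q$ has type 2. Let $\gamma$ be the least ordinal in $N[q]\setminus N$, and let $\kappa$ be the least ordinal of $N$ above $\gamma$. Then $\omega_1<\gamma<\kappa<\nu$ and
\begin{equation}\label{end}
N[q]\cap\gamma=N\cap\gamma=N\cap\kappa.
\end{equation}
The ordinal $\kappa$ is a regular cardinal. Otherwise $N$ contains a cofinal map $f:\mu\to\kappa$ with $\mu<\kappa$. The least $\xi$ with $f(\xi)\ge\gamma$ then lies in $N[q]\cap\gamma$, so $f(\xi)\in N$, contrary to (\ref{end}).

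By \hyp, $N$ contains a club $C\subseteq\kappa$ of singular limit ordinals. Note that $\min C<\gamma$. If $\sup(C\cap\gamma)$ were less than $\gamma$, it would lie in $N$, and so would the next element of $C$, contrary to (\ref{end}). Hence $\gamma\in C$. So $\lambda=\cf\gamma$ is less than $\gamma$, and belongs to $N$. By (\ref{end}) again, $h_\gamma$ maps $N\cap\lambda$ onto a cofinal subset of $N\cap\kappa$. Therefore
\begin{equation}\label{sup}
\chi_N(\kappa)=\gamma\ \text{ if }\lambda=\omega,\qquad\chi_N(\kappa)=h_\gamma(\chi_N(\lambda))\ \text{ if }\lambda>\omega.
\end{equation}

Write each model $N$ as an increasing union of finite sets $N^t$, and put $N^t[q]=\{\tau_i(a,q):i\le t,\ a\in N^t\}$. Let $k^0_N(q)$ be the least $t$ satisfying the relevant condition below. Each condition persists as $t$ grows.
\begin{itemize}
\item If $q\in N$: $q\in N^t$.
\item If $q$ has type 1: there is $\varepsilon\in N^t[q]$ with $\delta_N\le\varepsilon<\omega_1$ and $e_{\varepsilon+1}(\delta_N)\le t$.
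\item If $q$ has type 2: $\gamma\in N^t[q]$ and $\kappa,\lambda\in N^t$.
\item If $q$ has type 3: no condition.
\end{itemize}
For $q\in T(N)$, let $k_N(q)=k_N^0(q)$. For any other $q$, take the least $m$ with $q|m\notin N$, and let $k_N(q)=\max\{m,k_N^0(q|m)\}$.

Now let $S$ and $t$ be given. Pressing down, we may assume that $N^t$ is the same finite set $R$ for all $N\in S$. Then for each $q$ the finite set $N^t[q]$ does not depend on $N\in S$. Let $\kappa_1<\dots<\kappa_n$ list $\omega_1$, $\omega_2$ and the uncountable regular cardinals in $R\cap\nu$. Take the $N_\alpha$ from Lemma~\ref{gaps}. We claim that the sets
\[Y_\alpha=\{q\in H\setminus N_\alpha:k^0_{N_\alpha}(q)\le t\}\]
form a point-finite sequence. If not, some $q$ lies in infinitely many $Y_\alpha$, and we may assume it has the same type over all the corresponding models.

\textbf{Type 1.} A single $\varepsilon$ serves for infinitely many $\alpha$. This is impossible, because the $\delta_{N_\alpha}$ are distinct and $e_{\varepsilon+1}$ is injective.

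\textbf{Type 2.} There are $\alpha<\beta$ which give the same $\gamma$, the same $\lambda$, and the same $\kappa=\kappa_l$, where $l\ge2$. Let $\zeta$ be as in Lemma~\ref{gaps}(ii). By (\ref{end}) for $N_\beta$ we have $\chi_{N_\alpha}(\kappa)\le\zeta<\gamma$. So (\ref{sup}) for $N_\alpha$ gives $\lambda>\omega$ and $\chi_{N_\alpha}(\kappa)=h_\gamma(\chi_{N_\alpha}(\lambda))$. As $\lambda\in R$, we have $\lambda\le\kappa_{l-1}$.

Let $\xi<\lambda$ be greatest with $h_\gamma(\xi)\le\zeta$. Then $\xi\ge\chi_{N_\alpha}(\lambda)$. Both $\xi$ and $h_\gamma(\xi)$ lie in $N_\beta[q]\cap\gamma\subseteq N_\beta$, so $h_\gamma(\xi)=\zeta$ by the minimality of $\zeta$. If $\xi=\xi'+1$, then $\xi'$ is at least the limit ordinal $\chi_{N_\alpha}(\lambda)$, and $h_\gamma(\xi')\in N_\beta$ contradicts that minimality. So $\xi$ is a limit, and $\cf\zeta=\cf\xi<\lambda\le\kappa_{l-1}$. This contradicts Lemma~\ref{gaps}(ii).

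\textbf{Type 3.} Take two of the indices, $\alpha<\beta$. Every term of $\pi(q)$ lies in $N_\alpha[q]\cap\nu\subseteq N_\alpha$, so $q\in T(N_\alpha)$. By Lemma~\ref{gaps}(iii), $q\in Z$ for some $Z\in N_\beta$. Take an injection $f:Z\to\nu$ in $N_\beta$. Then $f(q)\in N_\beta[q]\cap\nu\subseteq N_\beta$, and so $q\in N_\beta$, a contradiction.

This proves the claim. Put $T_\alpha=Y_\alpha\cap T(N_\alpha)$, and let $E_\alpha$ be the set of $\sigma\in\Gamma_t$ such that $\sigma\res m\in Y_\alpha$ for some $m\le t$. Then $R$ and $F=(t,(E_\alpha),(T_\alpha))$ are as required.
\end{proof}

\subsection{The Construction}

For the rest of this section assume \hyp, and fix the functions $k_N$. Fix also non-decreasing functions $g_\delta:\omega\to\omega+1$, for $\delta<\omega_1$, which increase with $\delta$ in the order $\le^*$ of eventual domination, and which have no common $\le^*$-bound in $\omega^\omega$. We may always let every $g_\delta$ be constantly $\omega$, and then condition (P4) below is vacuous. A different choice is needed only in Theorem~\ref{km}.

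\subsubsection{Points, Nodes and Rich Sets}

A \emph{point} will be a quadruple $y=(\ell_y,N_y,F^y,p_y)$ in $H$. It consists of a natural number $\ell_y$ (the \emph{level}), a model, a fan, and a partial function on $\omega$. It will determine a function $c_y:H\to\omega+1$. A \emph{node} is a pair $(y,t)$, where $y$ is a point and $\ell_y<t<\omega$. We call $t$ its \emph{index}. A node names a basic neighborhood of $y$, and $p_y$ records the neighborhoods of higher points in which $y$ lies.

We need some notation before saying which quadruples are points. Write $\delta_y=\delta_{N_y}$ and $g_y=g_{\delta_y}$, and define
\begin{gather*}
k_y(q)=\max\bigl(\{k_{N_y}(q)\}\cup\{e_{\delta_y}(\alpha):\alpha<\delta_y,\ q\in F^y_\alpha\}\bigr),\\
D(y,t)=\{q\in H:k_y(q)\le t\}.
\end{gather*}
The sets $D(y,t)$ increase with $t$ and cover $H$. Since $e_{\delta_y}$ is injective,
\begin{equation}\label{own}
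D(y,t)\text{ meets }F^y_\alpha\text{ for only finitely many }\alpha<\delta_y.
\end{equation}

Let $s=(y,t)$ be a node. A partial function $p$ on $\omega$ \emph{enters} $s$ if $p(\ell_y)=(y,t')$ for some $t'\ge t$, and $p\res(\ell_y,t]=p_y\res(\ell_y,t]$. The \emph{block} of $s$ is the finite function
\[p_s=\{(\ell_y,s)\}\cup\bigl(p_y\res(\ell_y,t]\bigr),\]
whose values are nodes. Split the set $\bigcup\{D(s'):s'\in\ran p_s\}$ into its part $D^+(s)$ inside $N_y$ and its part $D^-(s)$ outside $N_y$.

A sequence of nodes $s_i=(y_i,t_i)$, for $i<\omega_1$, is \emph{uniform}, with \emph{level} $m<\omega$ and \emph{bound} $b<\omega$, if:
\begin{itemize}
\item for all $i$, $\ell_{y_i}=m$, $\delta_{y_i}\ge i$, and all nodes in $\ran p_{s_i}$ have index at most $b$;
\item $\bigcup_iD^+(s_i)$ is countable; and
\item there is a fan $G$ with $D^-(s_i)\subseteq G_i$ for all $i$.
\end{itemize}
It is \emph{$F$-sparse} if $(D^-(s_i))$ is $F$-sparse. Both properties pass to subsequences. A set $A$ of nodes is \emph{rich} if, for every fan $F$ and every $n$, it contains a uniform $F$-sparse sequence of level greater than $n$.

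Now $x=(\ell,N,F,p)$ is a \emph{point} if $\ell<\omega$, $N$ is a model, $F$ is a fan, $p$ is a function with $\dom p\subseteq(\ell,\omega)$, and the following hold.
\begin{itemize}
\item[(P1)] Each $p(m)$ is a node $(y,t)$ with $\ell_y=m$ and $\delta_y\ge\delta_N$.
\item[(P2)] There is a function $c_x:H\to\omega+1$, with $c_x^{-1}\{\omega\}=N$, which agrees with $c_y$ on $D(y,t)$ for every $(y,t)\in\ran p$, and has value $\ell$ at all remaining elements of $H\setminus N$.
\item[(P3)] For every rich set $A\in N$, the function $p$ enters some node of $A$.
\item[(P4)] If $l<m$, $p(l)=(y,t)$ and $p(m)=(z,r)$, then either $p_y(m)=(z,r)$ or $r\le g_y(m)$.
\end{itemize}
This is a definition by recursion on rank, since all points and nodes mentioned, including the members of the sets $A\in N$, lie in the transitive closure of $x$. The function $c_x$ is unique, and by induction $c_x(q)\ge\ell_x$ for all $q$. Let $X$ be the set of all points.

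Condition (P3) concerns only rich sets which are elements of $H$. There are enough of these.

\begin{lemma}\label{shrink}
Every rich set $A$ has a rich subset which is an element of $H$.
\end{lemma}

\begin{proof}
Fix $n$, $l$, and a point-finite sequence $E=(E_\alpha)$ of subsets of $\Gamma_l$. There are at most $\nu$ such triples. So it suffices to find $A'\subseteq A$, of size at most $2^{\ctm}$, which contains a uniform $F$-sparse sequence of level greater than $n$ for every fan of the form $F=(l,E,T)$.

For each point-finite sequence $T=(T_\alpha)$ of thin sets, choose such a sequence $\mathbf{s}^T$ in $A$. Choose a fan $(l',E',T')$ witnessing that $\mathbf{s}^T$ is uniform, and let $Z_T=\bigcup_iT'_i$. Both $\bigcup_\alpha T_\alpha$ and $Z_T$ have size at most $\ctm$. Closing off in $\ctm^+$ steps, we obtain $Z\subseteq H$, of size at most $2^{\ctm}$, such that $Z_T\subseteq Z$ whenever $\bigcup_\alpha T_\alpha\subseteq Z$. There are at most $2^{\ctm}$ such $T$. Let $A'$ consist of the terms of the corresponding sequences $\mathbf{s}^T$.

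Now let $T$ be arbitrary. Let $(s_i)$ and $(l',E',T')$ be the objects chosen for $(T_\alpha\cap Z)_\alpha$. Each $T_i'$ is contained in $Z$, so
\[D^-(s_i)\cap(T_\alpha\setminus Z)\subseteq\{q\in T_\alpha:q|l'\in E_i'\}.\]
Since $T_\alpha$ is thin and $E'$ is point-finite, for fixed $\alpha$ this set is non-empty for only countably many $i$. Passing to a subsequence, we may assume that $D^-(s_i)$ misses $T_\alpha\setminus Z$ whenever $\alpha<i$. This subsequence lies in $A'$ and is $(l,E,T)$-sparse.
\end{proof}

\subsubsection{Existence of Points and Rich Sets}

\begin{lemma}\label{points}
There is a club $\mathcal{C}$ of models with the following property. For every $N\in\mathcal{C}$, $\ell<\omega$ and fan $F\in N$, there are a point $(\ell,N,F,p)$ and an ordinal $\alpha\in[\delta_N,\omega_1)$ such that, for each $t$, the set $J_t=\bigcup\{D(p(m)):m\in\dom p,\ m\le t\}$ satisfies:

(i) $J_t\cap N\subseteq R$ and $J_t\setminus N\subseteq G_\alpha$, for some countable $R\in N$ and some fan $G\in N$; and

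(ii) $J_t\setminus N$ meets $F_\beta$ for only finitely many $\beta<\delta_N$.
\end{lemma}

\begin{proof}
Let $A\in H$ be rich, $G$ a fan, and $n<\omega$. By Lemma~\ref{sparse}, $A$ contains a uniform $G$-sparse sequence $(s_i)$, of level greater than $n$, with $D^-(s_i)\cap G_i=\emptyset$ for all $i$ outside a finite set. There is a fan $G'$ with $G_i\cup D^-(s_i)\subseteq G_i'$ for all $i$. Let $\Phi(A,G,n)\in H$ be a tuple listing the sequence, its level and bound, the finite set, the fan $G'$, and the countable set $\bigcup_iD^+(s_i)$. Let $\mathcal{C}$ consist of the models closed under $\Phi$.

Take $N$, $\ell$ and $F$ as in the statement. If $N$ has no rich element, then $p=\emptyset$ and $\alpha=\delta_N$ will do. Otherwise list the rich elements of $N$ as $A_0,A_1,\dots$, each appearing infinitely often. Put $G^0=F$ and $b_{-1}=\ell$. Recursively, let $\Phi(A_j,G^j,b_{j-1})$ provide a sequence $(s_i^j)_i$ with level $m_j$ and bound $b_j$, a fan $G^{j+1}$, and a countable set $R_j$. All of these belong to $N$, the exceptional finite sets are contained in $\delta_N$, and
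\[\ell<m_0<b_0<m_1<b_1<\cdots.\]
For every $\alpha\in[\delta_N,\omega_1)$ we have $D^-(s^j_\alpha)\subseteq G_\alpha^{j+1}\setminus G_\alpha^j$, and the sets $G^j_\alpha$ increase with $j$. Together with (\ref{miss}), this gives:
\begin{equation}\label{fit}
\begin{gathered}
\text{the sets }D^-(s_\alpha^j),\ j<\omega,\text{ are pairwise disjoint and miss }N,\\
\text{and }D^+(s_\alpha^j)\subseteq R_j\subseteq N.
\end{gathered}
\end{equation}

We next choose $\alpha$, and discard some $j$, so as to secure (P4). For rich $A\in N$, let $f_A(m)=b_j$, where $j$ is least with $A_j=A$ and $m_j\ge m$. Fix a countable $\alpha\ge\delta_N$ such that $g_\alpha\not\le^*f_A$ for all these $A$. As $g_\alpha$ is non-decreasing, for each $A$ there are infinitely many $j$ with $A_j=A$ and $b_j\le g_\alpha(m_j)$. Write $s^j=s_\alpha^j=(y_j,t_j)$. By uniformity and (P1), every point $z$ occurring in the block of some $s^j$ has $\delta_z\ge\alpha$, so $g_\alpha\le^*g_z$. Blocks are finite. Hence we can recursively choose $L\subseteq\omega$ so that every rich $A\in N$ is $A_j$ for some $j\in L$, and so that $b_j\le g_z(m_j)$ whenever $i<j$ are in $L$ and $z$ occurs in the block of $s^i$.

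The block of $s^j$ has domain inside $[m_j,b_j]$. So $p=\bigcup_{j\in L}p_{s^j}$ is a function, and it enters $s^j$ for each $j\in L$. This gives (P3), and (P1) is clear. For two values of $p$ in the same block, (P4) holds by the definition of a block and by (P4) for $y_j$. For values in different blocks it holds by the choice of $L$, since $g_z$ is non-decreasing.

By (\ref{fit}) we may define $c$ to be $\omega$ on $N$, to be $c_{y_j}$ on $D^-(s^j)$ for $j\in L$, and to be $\ell$ elsewhere. As $D^-(s^j)$ misses $N_{y_j}$, the function $c$ is finite outside $N$. On $D^+(s^j)$ both $c$ and $c_{y_j}$ equal $\omega$. So for each $(z,r)\in\ran p_{s^j}$, where $j\in L$, we have $c=c_{y_j}=c_z$ on $D(z,r)$. This is (P2).

Finally, $J_t\subseteq\bigcup_{j\le t}(D^+(s^j)\cup D^-(s^j))$. So (i) holds with $R=\bigcup_{j\le t}R_j$ and $G=G^{t+1}$. Statement (ii) holds because $(s^j_i)_i$ is $G^j$-sparse, $F_\beta\subseteq G^j_\beta$, and $\delta_N\le\alpha$.
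\end{proof}

\begin{lemma}\label{rich}
Let $A_0$ and $A_1$ be sets of nodes such that every point $y$ has a node $(y,t)$ in $A_0\cup A_1$. Then $A_0$ or $A_1$ is rich.
\end{lemma}

\begin{proof}
Suppose not. Taking the termwise union of two fans, we find a fan $F$ and an $n$ such that neither set contains a uniform $F$-sparse sequence of level greater than $n$.

For each $N\in\mathcal{C}$ with $F\in N$, Lemma~\ref{points} gives a point $y_N$, with level $n+1$, model $N$ and fan $F$, and an ordinal $\alpha(N)$. Choose $t$ and $e$ with $s_N=(y_N,t)\in A_e$. Choose $R$ and $G$ as in Lemma~\ref{points}(i) for this $t$, and let $b$ bound the indices in the block of $s_N$. Pressing down, $t$, $e$, $R$, $G$ and $b$ are constant on a stationary set $S$.

Apply Proposition~\ref{codes} to $S$ and $t$, obtaining models $N_i$, a finite set $R'$ and a fan $G'$. We have $\alpha(N_i)\ge\delta_{N_i}\ge i$. So, passing to a subsequence, we may assume that $\alpha(N_i)$ is strictly increasing. Since $k_{y_N}\ge k_N$,
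\[D^+(s_{N_i})\subseteq R'\cup R\quad\text{and}\quad D^-(s_{N_i})\subseteq G'_i\cup G_{\alpha(N_i)}.\]
Hence $(s_{N_i})$ is a uniform sequence in $A_e$ of level $n+1$. It is $F$-sparse by (\ref{own}) and Lemma~\ref{points}(ii), because $i\le\delta_{N_i}$. This is a contradiction.
\end{proof}

\subsubsection{The Topology}

For a node $(y,t)$, let
\[B(y,t)=\{y\}\cup\{x\in X:p_x\text{ enters }(y,t)\}.\]
These sets decrease as $t$ grows, and their intersection is $\{y\}$. If $x\in B(y,t)$ and $x\ne y$, then $\ell_x<\ell_y$ and $B(x,t)\subseteq B(y,t)$. So the sets $B(y,t)$ form a base of open neighborhoods at $y$ for a $T_1$ topology on $X$. For $n<\omega$ and $q\in H$, define
\[U_n=\{x\in X:\ell_x\le n\},\qquad W_q=\{x\in X:q\notin N_x\}.\]

\begin{lemma}\label{pieces}
Each $U_n$ is open and metrizable. Each $W_q$ is clopen and metrizable.
\end{lemma}

\begin{proof}
Clearly $U_n$ is open. Fix $t>n$. For $x\in U_n$, consider the nodes $p_x(m)$ which have $m\le n$ and index at least $t$. If there are none, let $y=x$. Otherwise let $y$ be the point in the one with $m$ greatest. Put
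\[\sigma_t(x)=\bigl(y,\ p_x\res(\ell_y,t]\bigr).\]
The function $\sigma_t$ is constant on $B(x,t)$, so its fibers partition $U_n$ into relatively clopen sets. If $t$ exceeds the index of every $p_x(m)$ with $m\le n$, then the fiber containing $x$ lies in $B(x,t)$. So the $T_1$ space $U_n$ has a $\sigma$-discrete base of clopen sets, and is metrizable.

By (P2), the function $x\mapsto c_x(q)$ is constant on $B(y,t)$ once $t\ge k_y(q)$. So the sets $\{x:c_x(q)=r\}$, for $r\le\omega$, partition $X$ into open sets. Those with $r$ finite have union $W_q$, and the $r$th is contained in $U_r$. Hence $W_q$ is clopen and is a topological sum of metrizable spaces.
\end{proof}

\section{Main Results}

\subsection{Normal Unions of Open Metrizable Subspaces}

Call a subset of $X$ \emph{small} if it is contained in some $W_q$.

\begin{prop}\label{small}
Assume \hyp.

(i) Countable unions of small sets are small.

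(ii) No set $X\setminus U_n$ is small.

(iii) Of any two disjoint closed subsets of $X$, at least one is small.
\end{prop}

\begin{proof}
If $q$ is the sequence $(q_j)_{j<\omega}$, then every model containing $q$ contains every $q_j$. So $\bigcup_jW_{q_j}\subseteq W_q$, which gives (i). For (ii), given $q$, Lemma~\ref{points} provides points $x$ of every level with $q\in N_x$.

For (iii), let $C_0$ and $C_1$ be disjoint closed sets. Let $A_e$ be the set of nodes $s$ with $B(s)\cap C_e=\emptyset$. By Lemmas~\ref{rich} and~\ref{shrink}, for some $e$ there is a rich $A\subseteq A_e$ with $A\in H$. If $x\notin W_A$, then $A\in N_x$. By (P3), $x\in B(s)$ for some $s\in A$, and so $x\notin C_e$. Thus $C_e\subseteq W_A$.
\end{proof}

\begin{theorem}\label{main}
Suppose there is no weakly Mahlo cardinal below $\beth_\omega$. Then there is a collectionwise normal Dowker space which is the union of an increasing sequence of open metrizable subspaces. In particular, it has a $\sigma$-disjoint base and is not paracompact.
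\end{theorem}

\begin{proof}
Take $X=\bigcup_nU_n$. We know that $X$ is $T_1$, and that the $U_n$ are open and metrizable.

Let $\{C_i:i\in I\}$ be a non-empty discrete family of non-empty closed sets. Then $|I|\le2^\nu$. The sets $J\subseteq I$ for which $\bigcup_{i\in J}C_i$ is small form a $\sigma$-ideal, possibly improper. By Proposition~\ref{small}(iii) it contains $J$ or $I\setminus J$, for every $J$. There is no measurable cardinal at or below $2^\nu=\beth_{\omega+1}$, so the ideal contains $I\setminus\{i_0\}$ for some $i_0$. Take $W_q$ containing every $C_i$ with $i\ne i_0$. In the clopen metrizable subspace $W_q$, expand the sets $C_i\cap W_q$ to disjoint open sets $O_i$. Adding $X\setminus W_q$ to $O_{i_0}$ gives a separation of the whole family. So $X$ is collectionwise normal.

If $X$ were countably paracompact, there would be closed sets $C_n\subseteq U_n$ covering $X$. Each $C_n$ misses the closed set $X\setminus U_n$, so it is small by Proposition~\ref{small}(ii) and (iii). Then $X$ is small by (i), contradicting (ii).
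\end{proof}

A $\sigma$-disjoint base is point-countable, so we deduce the following in ZFC.

\begin{theorem}\label{consequences}
Each of these statements implies that there is a weakly Mahlo cardinal below $\beth_\omega$:

(i) every normal space with a $\sigma$-disjoint base is paracompact;

(ii) every normal union of countably many open metrizable subspaces is metrizable;

(iii) every collectionwise normal space with a point-countable base is paracompact;

(iv) every first countable normal space is countably paracompact.

In particular, all four fail if $\aleph_\omega$ is a strong limit.
\end{theorem}

For (iv), Good's theorem \cite{Go} gives greater consistency strength, namely an inner model with a measurable cardinal. What Theorem~\ref{consequences} adds in that case is a restriction on cardinal arithmetic in the universe itself.

\subsection{A $\K(M)$-metrizable Dowker Space}

\begin{theorem}\label{km}
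Assume \hyp\ and $\mathfrak{b}=\omega_1$. Then the space in Theorem~\ref{main} can be taken to be $\K(\omega^\omega)$-metrizable. In particular, GCH implies that there is a $\K(\omega^\omega)$-metrizable Dowker space.
\end{theorem}

\begin{proof}
Since $\mathfrak{b}=\omega_1$, we may construct $X$ with every $g_\delta$ in $\omega^\omega$. For compact $K\subseteq\omega^\omega$, let $f_K\in\omega^\omega$ be the pointwise supremum of $K$. Let $\B_{K,n}$ consist of the sets $B(y,t)$ such that $t\le n$, $g_y\le f_K$ pointwise, and $p_y(m)$ has index at most $f_K(m)$ for all $m\in\dom p_y$. These families increase with $K$ and $n$, and every $B(y,t)$ belongs to one of them. It remains to show that $\B_{K,n}$ is locally finite.

Let $z$ be a point of level $m$, and take $r>\max\{m,n,f_K(m)\}$. Suppose $(y,t)$ is as in the definition of $\B_{K,n}$, and $x\in B(z,r)\cap B(y,t)$.

Suppose $\ell_y<m$. Then $x\ne z$, so $p_x(m)=(z,r')$ for some $r'\ge r>f_K(m)$. Either $p_y(m)=(z,r')$ or $r'\le g_y(m)$: this is trivial if $x=y$, and is (P4) otherwise. Both alternatives give $r'\le f_K(m)$, a contradiction.

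If $\ell_y=m$, then $y=z$. If $\ell_y>m$, then $\ell_y<n<r$, so $y$ is the point in the node $p_x(\ell_y)=p_z(\ell_y)$. Hence there are only finitely many possibilities for $(y,t)$.
\end{proof}

This space is first countable, and it is $\K(\omega^\omega)$-paracompact in the sense of \cite{FGM}, since $\K(\omega^\omega)\times\N$ is Tukey equivalent to $\K(\omega^\omega)$. So under GCH both parts of \cite[Question~4]{FGM} have a positive answer, and countable paracompactness cannot be dropped from the two paracompactness theorems which prompted that question.

\subsection{With Random Reals}

The usual models of the Normal Moore Space Conjecture have a weakly Mahlo continuum, so \hyp\ fails in them. One might therefore hope that the Product Measure Extension Axiom (PMEA), which implies that conjecture \cite{Ny}, also rules out our example. It does not. In a forcing extension we give $X$ the topology generated by its ground model open sets.

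\begin{theorem}\label{random}
Assume \hyp. After forcing with any probability measure algebra, $X$ is still a Dowker space which is the union of countably many open metrizable subspaces.
\end{theorem}

\begin{proof}
Work first in the ground model. The intersection of two non-small closed sets is non-small, since otherwise removing some $W_q$ from both would contradict Proposition~\ref{small}. So there is an ultrafilter $\mathcal{V}$ on $X$ containing all non-small closed sets. It contains each $X\setminus W_q$. Hence a closed set is small if and only if it is not in $\mathcal{V}$.

Let $(\mathbb{B},\mu)$ be the measure algebra, and let $\dot C$ be a name for a closed subset of $X$. Let $a(x)\in\mathbb{B}$ be the truth value of `$x\in\dot C$'. The truth values of `$B(x,t)\cap\dot C=\emptyset$' increase to the complement of $a(x)$. So for every $x$ and $\varepsilon>0$,
\begin{equation}\label{usc}
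\mu(a(w)\setminus a(x))<\varepsilon\quad\text{for all $w$ in some neighborhood of $x$.}
\end{equation}
In particular, $x\mapsto\mu(a(x)\setminus b)$ is upper semicontinuous for each $b\in\mathbb{B}$. We claim that $a(x)$ converges in measure along $\mathcal{V}$.

Let $f(x)\in L^2(\mu)$ be the indicator of $a(x)$. Let $\Lambda$ be an orthonormal basis for the closed span of $f[X]$, so that $|\Lambda|\le2^\nu$. For $I\subseteq\Lambda$, let $Q_I$ be the corresponding orthogonal projection. Then $\rho(I)=\lim_{\mathcal{V}}\|Q_If(x)\|^2$ is a finitely additive measure on all subsets of $\Lambda$. We check that it is countably additive.

Let $I_n$ decrease to $\emptyset$, and let $\varepsilon>0$. Put $r=\lim_{\mathcal{V}}\mu(a(x))$. The closed sets $\{x:\mu(a(x))\ge r+1/j\}$ are small, so they all lie in one $W_q$. The set
\[Y=\{x\in X\setminus W_q:\mu(a(x))\ge r-\varepsilon\}\]
is closed and non-small, and $r-\varepsilon\le\mu(a(x))\le r$ on $Y$. So by (\ref{usc}), if $x\in Y$, then $\|f(w)-f(x)\|^2<3\varepsilon$ for all $w\in Y$ near $x$. The sets $Y_n=\{x\in Y:\|Q_{I_n}f(x)\|^2<\varepsilon\}$ cover $Y$, so some $Y_n$ is non-small. Its closure is in $\mathcal{V}$, and $\|Q_{I_n}f(x)\|^2<9\varepsilon$ on that closure. Hence $\rho(I_n)\le9\varepsilon$, as needed.

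By Ulam's theorem, a non-zero countably additive finite measure on all subsets of $\Lambda$ which vanishes on points yields a measurable cardinal at most $|\Lambda|$, or a real-valued measurable cardinal at most $\ctm$. By Solovay's theorem the latter is weakly Mahlo (see \cite[Chapters 10 and 22]{Je}). Neither is possible here, so $\rho$ is concentrated on a countable set. Thus $\rho(\Lambda\setminus I)$ is arbitrarily small for suitable finite $I$. As $f$ is bounded, it converges in norm along $\mathcal{V}$. This proves the claim.

Let $a\in\mathbb{B}$ be the limit. The closed sets $\{x:\mu(a(x)\setminus a)\ge1/j\}$ are not in $\mathcal{V}$, so they all lie in one $W_q$. Hence the complement of $a$ forces $\dot C\subseteq W_q$. Names for two disjoint closed sets have disjoint limits. So in the extension, one of any two disjoint closed sets is contained in a ground model set $W_q$.

The sets $W_q$ remain clopen and metrizable, so $X$ is normal in the extension. The $U_n$ remain open and metrizable. By the countable chain condition, countably many ground model sets $W_q$ are still contained in a single one. So all of Proposition~\ref{small} persists, and as in Theorem~\ref{main}, $X$ is not countably paracompact.
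\end{proof}

\begin{theorem}
If the existence of a strongly compact cardinal is consistent, then so is PMEA together with a Dowker space which is the union of countably many open metrizable subspaces.
\end{theorem}

\begin{proof}
Let $\kappa$ be strongly compact. A forcing of size less than $\kappa$ makes GCH hold below $\aleph_\omega$, and keeps $\kappa$ strongly compact. Construct $X$ there, and then add $\kappa$ random reals. PMEA holds in the extension by a theorem of Kunen (see \cite{Fl84}), and Theorem~\ref{random} applies.
\end{proof}

So \hyp\ is not necessary for such a space to exist, and it is natural to ask whether any hypothesis is needed.

\begin{ques}
Is there in ZFC a Dowker space with a $\sigma$-disjoint base? Is it enough that there be no weakly Mahlo cardinal at or below $\ctm$?
\end{ques}

\begin{ques}
Does \hyp\ alone imply that there is a $\K(M)$-metrizable Dowker space?
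\end{ques}

\begin{thebibliography}{99}

\bibitem{Ba} Z. Balogh, \emph{A normal screenable nonparacompact space in ZFC}, Proc. Amer. Math. Soc. \textbf{126} (1998), 1835--1844.

\bibitem{Be} M. G. Bell, \emph{On the combinatorial principle $P(\mathfrak{c})$}, Fund. Math. \textbf{114} (1981), 149--157.

\bibitem{CR} R. R. Carvalho and V. de O. Rodrigues, \emph{A Dowker $P$-space of cardinality $\aleph_2$ in ZFC}, arXiv:2612.09821.

\bibitem{CM} H. H. Corson and E. Michael, \emph{Metrizability of certain countable unions}, Illinois J. Math. \textbf{8} (1964), 351--360.

\bibitem{FGM} Z. Feng, P. Gartside and J. Morgan, \emph{$P$-paracompact and $P$-metrizable spaces}, arXiv:1501.01949.

\bibitem{Fl82} W. G. Fleissner, \emph{If all normal Moore spaces are metrizable, then there is an inner model with a measurable cardinal}, Trans. Amer. Math. Soc. \textbf{273} (1982), 365--373.

\bibitem{Fl84} W. G. Fleissner, \emph{The normal Moore space conjecture and large cardinals}, Handbook of Set-Theoretic Topology, North-Holland, 1984, 733--760.

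\bibitem{Go} C. Good, \emph{Large cardinals and small Dowker spaces}, Proc. Amer. Math. Soc. \textbf{123} (1995), 263--272.

\bibitem{Ha} A. Hajnal, \emph{Ulam-matrices for inaccessible cardinals}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{17} (1969), 683--688.

\bibitem{Je} T. Jech, \emph{Set Theory}, third millennium edition, Springer, 2003.

\bibitem{JKR} I. Juh\'asz, K. Kunen and M. E. Rudin, \emph{Two more hereditarily separable non-Lindel\"of spaces}, Canad. J. Math. \textbf{28} (1976), 998--1005.

\bibitem{Na} K. Nagami, \emph{Paracompactness and strong screenability}, Nagoya Math. J. \textbf{8} (1955), 83--88.

\bibitem{Ny} P. J. Nyikos, \emph{A provisional solution to the normal Moore space problem}, Proc. Amer. Math. Soc. \textbf{78} (1980), 429--435.

\bibitem{Pe} E. Pearl (ed.), \emph{Problems from Topology Proceedings}, arXiv:math/0312456.

\bibitem{Re} G. M. Reed, \emph{Set-theoretic problems in Moore spaces}, Open Problems in Topology, North-Holland, 1990, 163--181.

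\bibitem{Ru83} M. E. Rudin, \emph{A normal screenable nonparacompact space}, Topology Appl. \textbf{15} (1983), 313--322.

\bibitem{Ru90} M. E. Rudin, \emph{Some conjectures}, Open Problems in Topology, North-Holland, 1990, 183--193.

\end{thebibliography}

\end{document}
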